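# QUASI-PERIODIC FORCING OF CHAOTIC QUADRATIC MAPS — CONTINUITY OF NATURAL MEASURES

Claude

*Autonomous unpublished manuscript*

ABSTRACT. In the quadratic family the chaotic parameters are interlaced with periodic windows, and the natural measure depends discontinuously on the parameter. We show that a typical weak quasi-periodic forcing removes both phenomena.

We consider the maps $(\theta,x)\mapsto(\theta+\omega,\,1-ax^2+\epsilon\phi(\theta))$, where $\omega$ is Diophantine and $\phi$ belongs to a prevalent set of smooth functions. For almost every chaotic parameter $a_0$, every small $\epsilon>0$ and every $a$ with $|a-a_0|\le\epsilon$, the map has a unique absolutely continuous invariant probability measure. This measure describes almost all orbits and has a positive Lyapunov exponent. The measure and the exponent depend continuously on $(a,\epsilon)$, and tend to those of the unforced map as $\epsilon\to0$. Thus Jakobson's theorem holds over an irrational rotation, and it holds there on an open set of parameters.

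## 1. DEFINITIONS, STATEMENTS AND RELATED RESULTS

1.1. **Introduction.** A point is *generic* for an invariant probability measure $\mu$ if the averages of the point masses along its orbit converge weak\* to $\mu$. We call $\mu$ a *natural measure* if its generic points have positive Lebesgue measure. An *acip* is an absolutely continuous invariant probability measure.

Let $f_a(x)=1-ax^2$, $0<a<2$. Let $\mathcal G$ be the set of parameters for which $|Df_a^n(1)|$ grows exponentially (the Collet–Eckmann condition) and $|f_a^n(0)|$ is bounded below by a negative power of $n$. For $a\in\mathcal G$ the map $f_a$ has an acip. Jakobson [Jak81] proved that maps with an acip occur with positive probability, and the typical map is now understood.

**Theorem** (Lyubich [Lyu02], Avila and Moreira [AM05]). *For almost every $a\in(0,2)$, either $f_a$ has a hyperbolic periodic attractor or $a\in\mathcal G$.*

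So $f_a$ has a natural measure $\mu_a$ for almost all $a$. Thunberg [Thu98] showed that $a\mapsto\mu_a$ is discontinuous at every Benedicks–Carleson parameter, and on every set of full measure. Arbitrarily close to such a parameter there are periodic windows with entirely different statistics. As he points out, independent noise restores stability.

We ask whether randomness is needed for this. The simplest aperiodic fluctuation is a quasi-periodic one. It is deterministic, and has neither entropy nor mixing. Let $\mathbb T=\mathbb R^N/\mathbb Z^N$, let $\phi\in C^1(\mathbb T)$, and put
$$F_{a,\epsilon}(\theta,x)=\big(\theta+\omega,\ 1-ax^2+\epsilon\phi(\theta)\big).$$
We call $\omega$ *Diophantine* if the translation by $\omega$ is minimal and, for some $K$,
$$\operatorname{dist}(n\omega,0)\ge K^{-1}n^{-K}\quad\text{for all }n\ge1.\tag{1.1}$$

Given $a_0\in(0,2)$, let $-\beta<-1$ be the negative fixed point of $f_{a_0}$, and let $I=[-\frac{1+\beta}2,\frac{1+\beta}2]$. For $(a,\epsilon)$ near $(a_0,0)$, the map $F_{a,\epsilon}$ sends $\mathbb T\times I$ into its interior. We write $\lambda$ for normalized Lebesgue measure on $\mathbb T\times I$. For given $\theta$ we put
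$$f_n(x)=1-ax^2+\epsilon\phi(\theta+n\omega),\qquad f_{m,n}=f_{n-1}\circ\dots\circ f_m .$$

Following [HSY92], a Borel set $\mathcal P\subset C^r(\mathbb T)$ is *prevalent* if there is a random function $\psi$, with compactly supported law, such that $\phi_0+\psi\in\mathcal P$ almost surely for every $\phi_0\in C^r(\mathbb T)$. Prevalent sets are dense.

1.2. **Theorems and corollaries.** Fix $1\le r\le\infty$.

**Theorem A.** *There is a prevalent set $\mathcal P\subset C^r(\mathbb T)$ with the following property. For every $\phi\in\mathcal P$, every Diophantine $\omega$ and every $a_0\in\mathcal G$, there is an $\epsilon_0>0$ such that for all $(a,\epsilon)$ in the wedge*
$$\mathcal W=\{(a,\epsilon):\ 0\le\epsilon\le\epsilon_0,\ |a-a_0|\le\epsilon\}$$
*the following holds.*

(i) *$F_{a,\epsilon}$ has a unique acip $\mu_{a,\epsilon}$ on $\mathbb T\times I$. It is ergodic, and $\lambda$-almost every point is generic for it.*

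(ii) *For $\lambda$-almost every $(\theta,x)$,*
$$\lim_{n\to\infty}\frac1n\log|Df_{0,n}(x)|=\chi(a,\epsilon):=\int\log|2ax|\,d\mu_{a,\epsilon}>0 .$$

**Theorem B.** *In the setting of Theorem A, $\chi(a,\epsilon)$ is continuous on $\mathcal W$. So is $\int u\,d\mu_{a,\epsilon}$, for every bounded Borel function $u$. At the tip of the wedge, $\mu_{a_0,0}=\mathrm{Leb}\times\mu_{a_0}$.*

*Remark* 1. No parameter in $\mathcal W$ is excluded. For each $\epsilon>0$ the wedge contains a whole interval of values of $a$, including infinitely many periodic windows of the unforced family.

*Remark* 2. The wedge cannot be replaced by a half-disc. If $a_0$ is also a Benedicks–Carleson parameter, Theorem C of [Thu98] gives periodic attractors at parameters $a_n\to a_0$ whose measures do not tend to $\mu_{a_0}$. Each of them survives a sufficiently weak forcing.

The forced map has a torus of critical points, and in general some of their orbits hit the critical set again. So one cannot impose a Collet–Eckmann condition on all of them. We show instead that quick returns are sparse. Put $c_{m,n}=f_{m,n}(0)$. Let $d$ be *dyadic*, that is, a power of 2. We call the time $m$ *$d$-resonant* if
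$$|c_{m,n}|\le\exp(-d^{1/10})\quad\text{for some } n \text{ with } m<n\le m+d^2 .$$

**Theorem C.** *There is a prevalent set $\mathcal P\subset C^r(\mathbb T)$ with the following property. For every $\phi\in\mathcal P$, every Diophantine $\omega$ and every $a_0\in\mathcal G$, there are $d_*$ and $\epsilon_0>0$ such that for all $(a,\epsilon)\in\mathcal W$, all $\theta$ and all dyadic $d\ge d_*$:*

(R) *among any $d^{12}$ consecutive times, at most $d^4$ are $d$-resonant.*

Theorems A and B hold for every $\phi$ that satisfies the conclusion of Theorem C. We cannot verify (R) for a prescribed function such as $\cos2\pi\theta$, and our method does not cover analytic forcing.

In the corollaries, $\phi\in\mathcal P$ and $\omega$ is Diophantine. The first is a deterministic counterpart of stochastic stability.

**Corollary 1.** *For almost every $a\in(0,2)$ and all sufficiently small $\epsilon$, the map $F_{a,\epsilon}$ has a natural measure for which almost every point of $\mathbb T\times I$ is generic. This measure tends to $\mathrm{Leb}\times\mu_a$ as $\epsilon\to0$.*

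**Corollary 2.** *There are open sets $U_\epsilon\subset(0,2)$, with $|\mathcal G\setminus U_\epsilon|\to0$ as $\epsilon\to0$, such that for every $a\in U_\epsilon$ the map $F_{a,\epsilon}$ has an absolutely continuous natural measure with positive exponent. This measure is continuous in $a\in U_\epsilon$.*

1.3. **Related results.** Without forcing, $a\mapsto\mu_a$ is continuous, and even Hölder continuous, along suitable Cantor sets [Tsu96], [BBS15]. Stability under independent noise is proved in [BY92], [BV96] and [She13].

For deterministic forcing, Viana [Via97] obtained positive exponents when the base is a strongly expanding circle map and $a_0$ is a Misiurewicz parameter. The acip of these maps and its continuity are treated in [Alv00] and [AV02], and weaker expansion in the base is allowed in [BST03]. Expansion in the base is essential in these works.

Over a rotation, the quadratic family has been studied numerically, for example in [HH94]. Bjerklöv [Bje09] proved that it can have strange attractors with negative exponent. We know of no earlier proof of a positive exponent for additive quasi-periodic forcing.

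Several of our tools are borrowed:

- Binding to the critical orbit, and the use of sub-exponential derivative growth, come from Benedicks and Carleson [BC85].
- The recursion in Lemma 7 follows the idea of [NS91] and [BRSS08].
- Lemma 8 is a form of the hyperbolic times of [Alv00].
- Summing over a grid of orbits to obtain prevalence is due to Kaloshin and Hunt [KH07].
- Random functions on a torus, built from bumps at all scales, were used by Chulaevsky [Chu12] for Schrödinger operators.

## 2. PROPERTIES OF THE SET $\mathcal G$

2.1. **Constants and notation.** For an integer $K\ge2$, let $\mathcal G_K$ be the set of $a_0\le2-1/K$ for which $f=f_{a_0}$ satisfies
$$|Df^n(1)|\ge K^{-1}e^{n/K}\quad(n\ge0),\qquad |f^n(0)|\ge K^{-1}n^{-K}\quad(n\ge1),\tag{2.1}$$
and, for all intervals $J\subset\mathbb R$ and all $n\ge0$,
$$|f^n(J)|\le1/K\ \Longrightarrow\ |J|\le Ke^{-n/K}.\tag{2.2}$$
For a Collet–Eckmann polynomial, the components of the $n$th preimage of a small disc centered on the Julia set have diameters that are uniformly exponentially small in $n$ [PRS03]. Here the Julia set contains $[-\beta,\beta]$, and $f$ is uniformly expanding on the rest of $\mathbb R$. Hence $\mathcal G=\bigcup_K\mathcal G_K$. Note that $a_0\ge5/4$ on $\mathcal G$.

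In this section $a_0\in\mathcal G_K$, and $(f_n)$ is any *$\epsilon$-perturbation* of $f$:
$$f_n(x)=1-ax^2+t_n,\qquad |a-a_0|\le\epsilon,\quad |t_n|\le2K\epsilon .$$
We assume $\epsilon\le\epsilon_K$, where $\epsilon_K$ is small. All constants in this section depend only on $K$. We put
$$L=\log(1/\epsilon),\qquad B(w)=(-w,w),\qquad I'=[-1.1\beta,\,1.1\beta].$$
Then $1\le a\le2$, $|I'|\le4$, $f_n(I)\subset I$ and $f_n^{-1}(I')\subset I'$. Near $I'$ we have $|Df_n|\le5$ and $|Df|\le5$.

An *orbit* is a sequence in $I$ with $x_{n+1}=f_n(x_n)$. The *pull-back* to time $i$ of an interval $J\ni x_n$ is the component of $f_{i,n}^{-1}(J)$ that contains $x_i$.

**Lemma 1.** *If $n-m\le L/5$ and $f_{m,n}(x)\in I'$, then $|f_{m,n}(x)-f^{n-m}(x)|\le\epsilon^{1/2}$. Moreover, there is a $d_1$ such that if $d\ge d_1$ and $5d^2\le L$, then no time is $d$-resonant, and for all $m$*
$$|Df_{m+1,\,m+d^2}(c_{m,m+1})|\ge e^{2d}.\tag{2.3}$$

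*Proof.* The error is at most $C\epsilon5^{L/5}\le\epsilon^{1/2}$. Let $5d^2\le L$ and $1\le j\le d^2$. By (2.1),
$$c_{m,m+j}/f^j(0)=1+O(d^{2K}e^{-2d^2}).$$
Both remaining assertions now follow from (2.1). $\square$

2.2. **Distortion.** We use the following form of the Koebe principle.

**Lemma 2.** *Let $g$ be an inverse branch of $f_{m,n}$ defined on $B(w)$. If $|z|\le w/2$ and $z'\in B(w)$, then*
$$|g'(z)|\le16|g'(z')|,\qquad |g(z)-g(z')|\le16|g'(z')|\,|z-z'| .$$
*In particular $|g'(z)|\le8|g(B(w))|/w$, and $|g(B(w'))|\le16\,(w'/w)\,|g(B(w))|$ for $w'\le w/2$.*

*Proof.* The Schwarzian derivative of $g$ is non-negative, so $v=|g'|^{-1/2}$ is concave and positive on $B(w)$. Hence $v(z)\ge v(z')/4$. By concavity, $v\ge v(z')/4$ on the whole segment between $z$ and $z'$. $\square$

2.3. **First entries.**

**Lemma 3.** *There is an $h_*$ such that the following holds for $h_*\le h\le L/(20K)$. If $x_m,\dots,x_{n-1}\notin B(e^{-h})$ and $x_n\in B(e^{-h})$, then $f_{m,n}$ maps an interval around $x_m$ diffeomorphically onto $B(e^{-h/8})$.*

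*Proof.* Let $n_0=\lfloor L/5\rfloor$. By Lemma 1 and (2.2), if $k\le n_0$ and $f_{i,i+k}(J)\subset I'$, then
$$|f_{i,i+k}(J)|\le\frac1{2K}\ \Longrightarrow\ |J|\le Ke^{-k/K}.\tag{2.4}$$

Let $J_i$ be the pull-back of $B(e^{-h/8})$ to time $i$. Fix $k_1$ with $Ke^{-k_1/K}\le1/(2K)$. If $h_*$ is large, then $|J_i|\le1/(2K)$ for $n-i<k_1$. By (2.4) and downward induction, the same bound holds for all $i$. Using (2.4) once more,
$$|J_i|\le K\exp\big(-\min(n-i,n_0)/K\big).$$

Suppose that $0\in J_i$ for some $m\le i<n$, and put $k=n-i$. Then $|J_i|\ge|x_i|\ge e^{-h}$, so $\min(k,n_0)\le2Kh<n_0$. Hence $k\le2Kh$. Since $c_{i,n}\in B(e^{-h/8})$, Lemma 1 gives $|f^k(0)|\le2e^{-h/8}$. This contradicts (2.1) when $h_*$ is large. $\square$

2.4. **The effect of one kick.** A random change of a single $t_m$, even one much smaller than $\epsilon$, makes a quick return of the critical orbit unlikely.

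**Lemma 4.** *Let $t_m$ be uniformly distributed on a subinterval of $[-2K\epsilon,2K\epsilon]$ of length $\sigma\epsilon$, the other $t_n$ being fixed. If $(K+2)\log L\le h\le L/(20K)$, then*
$$\mathbb P\big(|c_{m,n}|<e^{-h}\text{ for some }m<n\le m+T\big)\le CTL^{K+3}\sigma^{-1}e^{-7h/8}.$$

*Proof.* Put $c_j=f^j(0)$, $\Delta_j=|Df^j(1)|$ and $z_j=c_{m,m+j}-c_j$. Let $k$ be the least integer with $\epsilon\Delta_k\ge L^{-K-3}$. By (2.1), $k\le2KL$. Also $\epsilon\Delta_j\le4L^{-K-3}$ for $j\le k$. We have $|z_1|\le C\epsilon$ and
$$z_{j+1}=Df(c_j)\Big(1+\frac{z_j}{2c_j}\Big)z_j+O(\epsilon).$$

We claim that $|z_j|\le L^{-2}|c_j|$ for $1\le j\le k+1$. If this holds up to some $j\le k$, then
$$|z_{j+1}|\le C\epsilon\Delta_j\sum_{i\le j}\Delta_i^{-1}\le CL^{-K-3}.$$
Since $|c_{j+1}|\ge K^{-1}(3KL)^{-K}$, the claim follows by induction.

So the critical orbit does not enter $B(e^{-h})$ at the times $m+1,\dots,m+k+1$. Moreover, $y=c_{m,m+k+1}$ is a monotone function of $t_m$, with derivative at least $\Delta_k/2$ in absolute value. Hence the law of $y$ has density at most $CL^{K+3}/\sigma$.

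Fix a later time $n$, and consider the set of $y\in I$ whose orbit first enters $B(e^{-h})$ at time $n$. By Lemma 3 it is covered by disjoint subintervals of $I'$, each mapped diffeomorphically onto $B(e^{-h/8})$. By Lemma 2 it occupies a proportion at most $16e^{-7h/8}$ of each of them. Now sum over $n$. $\square$

## 3. PROOF OF THEOREM C

The idea is that $d^2$ well separated resonances are so unlikely that we can afford to sum their probability over a fine grid of all parameters and all phases.

Fix a smooth $b:\mathbb R^N\to[0,1]$ that equals 1 on $[0,1]^N$ and is supported in $(-1,2)^N$. For $j\ge2$ and $k\in(\mathbb Z/2^j\mathbb Z)^N$, regard $b_{j,k}(\theta)=b(2^j\theta-k)$ as a function on $\mathbb T$. Put
$$\psi=c_0\sum_{j\ge2}2^{-j^2}\sum_k\zeta_{j,k}\,b_{j,k},$$
where the $\zeta_{j,k}$ are independent and uniformly distributed on $[-1,1]$. The law of $\psi$ has compact support in $C^\infty(\mathbb T)$. We choose $c_0>0$ so that $\|\psi\|_{C^1}\le1$ always.

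Fix $K$. Let $\Pi_d$ be the set of $(a,\epsilon,\omega,\theta)$ such that

- $e^{-5d^2}\le\epsilon\le\epsilon_K$;
- $|a-a_0|\le\epsilon$ for some $a_0\in\mathcal G_K$;
- $\omega$ satisfies (1.1).

Choose an $e^{-3d^2}$-dense subset $\Pi_d'\subset\Pi_d$ with at most $e^{Cd^2}$ points.

Call $m$ *nearly $d$-resonant* if $|c_{m,n}|\le2\exp(-d^{1/10})$ for some $m<n\le m+d^2$. Let $\mathcal N_{K,d}$ be the set of $\phi$ with $\|\phi\|_{C^1}\le K$ such that, for some point of $\Pi'_d$, the range $[0,d^{12})$ contains $d^2$ nearly $d$-resonant times at mutual distances at least $d^2$. This set is closed.

**Lemma 5.** *For every $\phi_0$ and all large $d$, we have $\mathbb P(\phi_0+\psi\in\mathcal N_{K,d})\le e^{-d^2}$.*

*Proof.* We may assume $\|\phi_0\|_{C^1}\le K+1$, since otherwise the probability is zero. Fix a point of $\Pi'_d$. The numbers $t_n=\epsilon(\phi_0+\psi)(\theta+n\omega)$ then always define an $\epsilon$-perturbation.

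By (1.1), the points $\theta+n\omega$, $0\le n<2d^{12}$, are $d^{-C}$-separated. So there is a $j=O(\log d)$ such that no support of a $b_{j,k}$ contains two of them. For each of these points choose a $b_{j,k}$ that equals 1 there, and condition on the coefficients of all the other bumps. The $t_n$, $0\le n<2d^{12}$, are then independent. Each is uniformly distributed on an interval of length $\sigma\epsilon$, where
$$\sigma\ge\exp(-C\log^2d).$$

We claim that a given time $m\in[0,d^{12})$ is nearly $d$-resonant with probability at most
$$\pi=\exp\big(-d^{1/10}/(50K)\big).$$

Suppose first that $d^{1/10}\ge2L$. The variable $t_{n-1}$ enters $c_{m,n}$ additively. So the probability is at most
$$d^2\cdot\frac{4\exp(-d^{1/10})}{\sigma\epsilon}\le4d^2\sigma^{-1}\exp(-d^{1/10}/2)\le\pi .$$

Suppose next that $d^{1/10}<2L$. We also have $L\le5d^2$. Hence Lemma 4 applies with $h=d^{1/10}/(40K)$ and $T=d^2$. Since $7/320>1/50$, it gives the claim for large $d$.

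Whether $m$ is nearly $d$-resonant depends only on $t_m,\dots,t_{m+d^2-1}$. These events are therefore independent for times at mutual distances at least $d^2$. Summing over the choices of times and over $\Pi'_d$, we obtain
$$\mathbb P(\phi_0+\psi\in\mathcal N_{K,d})\le e^{Cd^2}\big(d^{12}\pi\big)^{d^2}\le e^{-d^2}.\qquad\square$$

Let $\mathcal P$ be the set of $\phi$ which, for every $K$, belong to $\mathcal N_{K,d}$ for only finitely many dyadic $d$. This is a Borel set, and by the Borel–Cantelli lemma it is prevalent.

Let $\phi\in\mathcal P$, let $\omega$ be Diophantine and let $a_0\in\mathcal G$. Choose $K$ so that $\|\phi\|_{C^1}\le K$, $a_0\in\mathcal G_K$ and (1.1) holds. Choose a large $d_2$ with $\phi\notin\mathcal N_{K,d}$ for $d\ge d_2$. Put $d_*=d_1$, and take $\epsilon_0\le\epsilon_K$ with $\log(1/\epsilon_0)\ge5d_2^2$.

Let $(a,\epsilon)\in\mathcal W$ and $d\ge d_*$. If $5d^2\le L$, there are no $d$-resonant times, by Lemma 1. This includes the case $\epsilon=0$.

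Otherwise $d\ge d_2$ and $(a,\epsilon,\omega,\theta)\in\Pi_d$. Suppose that (R) fails. After translating $\theta$, we may assume that it fails in $[0,d^{12})$. We can then select $d^2$ resonant times in this range at mutual distances at least $d^2$. Passing to a nearest point of $\Pi'_d$ changes each relevant $c_{m,n}$ by at most
$$Cd^{12}\,5^{d^2}e^{-3d^2}\le\exp(-d^{1/10}).$$
Hence $\phi\in\mathcal N_{K,d}$, a contradiction. $\square$

## 4. GROWTH OF DERIVATIVES

From now on $\phi$, $\omega$ and $a_0$ are fixed and satisfy the conclusion of Theorem C. We write $F=F_{a,\epsilon}$. Constants may depend on these data, but not on $(a,\epsilon)\in\mathcal W$ or on $\theta$. We decrease $\epsilon_0$ finitely many times.

**Lemma 6.** *There is a $D_0$ such that for every integer $D\ge D_0$, and every orbit with $|x_i|\ge e^{-D}$ for $m\le i<n$,*
$$\log|Df_{m,n}(x_m)|\ge\frac{n-m}{D^2}-D^6.\tag{4.1}$$

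*Proof.* Increase $d_*$ so that it is dyadic, large, and at least $\max(d_1,h_*)$. Call $i$ a *return* if $|x_i|<e^{-d_*}$. Its *order* is the dyadic number $d>d_*$ with
$$e^{-d}\le|x_i|<e^{-d/2}.$$
A return of order $d$ is *resonant* if the time $i$ is $d$-resonant. All returns in $[m,n)$ have order less than $2D$.

*Free periods.* By Mañé's theorem ([MS93], Section III.5), $f$ is uniformly expanding outside any neighborhood of 0. This persists under small perturbations. So along $\ell$ consecutive times without a return, the derivative is at least $C^{-1}e^{\kappa_0\ell}$ for some $\kappa_0>0$.

If these $\ell$ times are immediately followed by a return, Lemmas 2 and 3 show that the derivative is also at least $e^{-d_*/8}/32$. A weighted geometric mean of the two bounds gives a $\kappa>0$ such that, in this case,
$$\log|\text{derivative}|\ge\kappa\ell-d_*/4.\tag{4.2}$$

*Bound periods.* We use induction on $D$. Let $i$ be a non-resonant return of order $d$, and put $\Delta_j=|Df_{i+1,i+1+j}(c_{i,i+1})|$. We claim that
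$$\Delta_{d^2-1}\ge e^{2d}.$$

If $5d^2\le L$, this is (2.3). Otherwise put $D'=\lceil d^{1/10}\rceil$. Then $D'<D$, and $D'\ge D_0$ if $\epsilon_0$ is small in terms of $D_0$. Since $i$ is not $d$-resonant, (4.1) for $D'$ applies to the critical orbit. It gives $\log\Delta_{d^2-1}\ge(d^2-1)/D'^2-D'^6\ge2d$. For $D=D_0$ only the first case occurs, which starts the induction.

Let $p\le d^2-1$ be the least integer with $x_i^2\Delta_p\ge e^{-d/10}$. By induction on $j<p$,
$$|x_{i+1+j}-c_{i,i+1+j}|\le2ax_i^2\Delta_j\le4e^{-d/10}.$$
Indeed $|c_{i,i+1+j}|>\exp(-d^{1/10})$, so the relative errors add up to at most $4d^2\exp(d^{1/10}-d/10)\le1/10$. For the same reason $|Df_{i+1,i+1+p}(x_{i+1})|\ge\Delta_p/2$. Thus
$$\log|Df_{i,i+1+p}(x_i)|\ge\log(|x_i|\Delta_p)\ge\frac d2-\frac d{10}.\tag{4.3}$$
We call $[i,i+p]$ the *bound period* of the return. The bound period of a resonant return is by definition the single time $i$. The logarithm of the derivative at that time is at least $-d$.

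*Blocks.* Starting at $m$, divide time into consecutive blocks. Each block consists of $\ell\ge0$ times without a return, followed by the bound period of a return of some order $d$. Give it the *credit*
$$g=\kappa\ell+d/10 .$$
If its return is resonant, give it also the *penalty* $2d$. By (4.2) and (4.3), the logarithm of the derivative along a block is at least its credit minus its penalty. The length $s$ of a block is at most $\ell+d^2$. Hence, for some $c>0$,
$$g\ge c\sqrt s\qquad\text{and}\qquad g\ge cs/D.\tag{4.4}$$

Let $[m,n')$ be the union of the blocks contained in $[m,n)$, and let $G$ be their total credit. Fix a dyadic $d$. Cut $[m,n')$ into windows of length $d^{12}$, the last one possibly shorter. By (R), the penalties of order $d$ in one window add up to at most $2d^5$.

Call a window *marked* if it has full length and contains the return of a block penalized at order $d$. By (4.4), the blocks that meet a marked window have total credit at least $cd^6$. A block meets at most three marked windows: those containing its two ends, and the one containing its return. So there are at most $3G/(cd^6)$ marked windows, and the total penalty of order $d$ is at most
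$$2d^5+\frac{6G}{cd}.$$

Penalties occur only for dyadic $d$ with $\sqrt{L/5}<d<2D$. If $\epsilon_0$ is small, they therefore add up to at most $CD^5+G/2$.

The remaining times $[n',n)$ consist of a period without returns, followed by at most $4D^2$ steps. At each of those steps the derivative is at least $e^{-D}$. Using $G\ge c(n'-m)/D$, we get
$$\log|Df_{m,n}(x_m)|\ge\frac{c'(n-m)}D-C'D^5 .$$
The constants $c'>0$ and $C'$ do not depend on $D_0$. So (4.1) follows if $D_0$ is large. $\square$

## 5. PROOF OF THEOREM A AND THEOREM B

5.1. **Visits near the critical set.** Write $F^n(\theta,x)=(\theta+n\omega,x_n)$. Let $\nu$ be a probability measure on $\mathbb T\times I$ whose projection to $\mathbb T$ is Lebesgue measure, and put
$$Q_n(t)=\nu\{|x_n|<e^{-t}\}.$$
Let $G_n(t)$ be the set of points such that $|x_n|<e^{-t}$ and $f_{0,n}$ maps an interval around $x$ diffeomorphically onto $B(e^{-t/2})$.

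**Lemma 7.** *There is a $t_0$, independent of $\nu$, with the following property. Suppose that $Q_m(s)\le As^{-20}$ for all $m<n$ and $s>0$. Then for $t\ge t_0$,*
$$Q_n(t)\le\nu(G_n(t))+(1+A/2)\,t^{-20}.$$

*Proof.* By (R) and the invariance of Lebesgue measure on $\mathbb T$, a given time is $d$-resonant with $\nu$-probability at most $d^{-8}$.

Put $w=e^{-t/2}$, and let $d_0$ be the largest dyadic number with $d_0^{1/10}\le t/2$. Thus $d_0\ge\frac12(t/2)^{10}$. Consider a point outside $G_n(t)$ with $|x_n|<e^{-t}$. Let $m=n-k$ be the last time before $n$ at which the pull-back of $B(w)$ contains 0. Then $|c_{m,n}|<w$.

If $k\le d_0^2$, the time $m$ is $d_0$-resonant. These cases have total probability at most $d_0^{-6}$.

If $k>d_0^2$, let $d$ be the least dyadic number with $d^2\ge k$. The time $m$ is $d$-resonant with probability at most $k^{-4}$. Suppose that it is not. Lemma 6 with $D=\lceil d^{1/10}\rceil\le2(4k)^{1/20}$ gives
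$$|Df_{m+1,n}(c_{m,m+1})|\ge e^{3\sqrt k}.$$
By the choice of $m$, one inverse branch of $f_{m+1,n}$ on $B(w)$ takes $x_n$ to $x_{m+1}$ and $c_{m,n}$ to $c_{m,m+1}$. By Lemma 2,
$$ax_m^2=|x_{m+1}-c_{m,m+1}|\le32\,w\,e^{-3\sqrt k}.$$
So $|x_m|<e^{-\sqrt k}$, and this has probability at most $Ak^{-10}$.

Altogether,
$$Q_n(t)\le\nu(G_n(t))+d_0^{-6}+\sum_{k>d_0^2}\big(k^{-4}+Ak^{-10}\big)\le\nu(G_n(t))+2d_0^{-6}+Ad_0^{-18}.$$
The lemma follows for large $t_0$. $\square$

Lemma 2 shows that $\lambda(G_n(t))\le32e^{-t/2}$. Increase $t_0$ so that $t_0\ge2$ and $32e^{-t/2}\le t^{-20}$ for $t\ge t_0$, and put $M=t_0^{20}$. Lemma 7 and induction on $n$ now give
$$\lambda\{|x_n|<e^{-t}\}\le Mt^{-20}\qquad\text{for all }n\ge0,\ t>0.\tag{5.1}$$

5.2. **Existence of an acip.** For an integer $D\ge D_0$, put $D_k=\max(D,\lceil k^{1/10}\rceil)$ and
$$H_n(D)=\{|x_{n-k}|\ge e^{-D_k}\text{ for }1\le k\le n\}.$$
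For any measure that satisfies (5.1), the complement of $H_n(D)$ has measure at most
$$M\sum_{k\ge1}D_k^{-20}\le2MD^{-10}.\tag{5.2}$$

**Lemma 8.** *There is a $\rho=\rho(D)>0$ such that for every point of $H_n(D)$, the map $f_{0,n}$ takes an interval around $x$ onto $(x_n-\rho,x_n+\rho)$, diffeomorphically and with distortion at most 2. Moreover, $\inf_{H_n(D)}|Df_{0,n}(x)|\to\infty$ as $n\to\infty$.*

*Proof.* By Lemma 6,
$$|Df_{n-k,n}(x_{n-k})|\ge\exp(k/D_k^2-D_k^6).$$
Taking $k=n$ gives the last assertion. It also follows that the numbers
$$s_k=|x_{n-k}\,Df_{n-k,n}(x_{n-k})|^{-1}$$
have sum at most a constant $\Sigma(D)$. Take $\rho\le1/(20\Sigma(D))$.

Let $|y_n-x_n|<\rho$. Suppose that we have pulled the interval back to time $n-k+1$ with distortion at most 2, and let $y_{n-k+1}$ be the point corresponding to $y_n$. Then
$$|y_{n-k+1}-x_{n-k+1}|\le4\rho s_k\cdot ax_{n-k}^2 .$$
So the next preimage exists, and $y_{n-k}^2=(1+\xi_k)x_{n-k}^2$ with $|\xi_k|\le4\rho s_k$. Since $\sum|\xi_k|\le1/5$, the distortion stays below 2. $\square$

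Cover $I$ by intervals of length $\rho$ and apply Lemma 8 in each fiber. Together with (5.2), this gives, for all Borel sets $E$, all $n$ and all $D\ge D_0$,
$$\lambda(F^{-n}E)\le2MD^{-10}+C(D)\,\lambda(E).\tag{5.3}$$

So the densities of the measures $\frac1n\sum_{i<n}F^i_*\lambda$ are uniformly integrable. A weak limit point in $L^1$ is the density of an acip $\mu$. This measure satisfies
$$\mu\{|x|<e^{-t}\}\le Mt^{-20},\qquad\mu(E)\le2MD^{-10}+C(D)\lambda(E),\tag{5.4}$$
and
$$\mu(E)=\lambda(E)\quad\text{whenever }F^{-1}E=E.\tag{5.5}$$

We also note that, for almost every $\theta$, the intervals of monotonicity of $f_{0,n}$ in $I$ have lengths tending uniformly to 0. If not, there would be a fixed interval $J$ on which all $f_{0,n}$ are monotone, for a set of $\theta$ of positive measure. For these $\theta$ we would have $\int_J|Df_{0,n}|\le|I|$. But $|Df_{0,n}|\to\infty$ in $\lambda$-measure, by (5.2) and Lemma 8.

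5.3. **Ergodicity.** Let $F^{-1}E=E$ and $\mu(E)>0$. Put $\nu=\mu|_E/\mu(E)$. This measure is invariant, so it projects to Lebesgue measure on $\mathbb T$, and $Q(t)=Q_n(t)$ does not depend on $n$. By (5.4), the number $A=\sup_tt^{20}Q(t)$ is finite. We first show that $A\le M$, however small $E$ may be.

In each fiber, $G_n(t)$ occupies a proportion at most $16e^{-t/2}$ of each of a family of disjoint intervals on which $f_{0,n}$ is monotone. For almost every $\theta$, the parts of these intervals inside $I$ become uniformly small as $n\to\infty$. Approximating the density of $\nu$ in $L^1$ by continuous functions, we get
$$\limsup_{n\to\infty}\nu(G_n(t))\le16e^{-t/2}.$$
Lemma 7 now gives $t^{20}Q(t)\le2+A/2$ for $t\ge t_0$. For $t<t_0$ we have $t^{20}Q(t)\le M$. Hence $A\le M$.

Fix $D$ with $2MD^{-10}\le1/2$. Take $\rho=\rho(D)$ smaller than the distance from $F(\mathbb T\times I)$ to $\mathbb T\times\partial I$. These choices do not depend on $E$ or on $(a,\epsilon)$. By (5.2), $\nu(H_n(D))\ge1/2$ for all $n$.

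Let $E_\theta$ denote the fiber of $E$ over $\theta$, and let $\eta>0$. For $\nu$-almost every $(\theta,x)$, the point $x$ is a density point of $E_\theta$. By Lemma 8, for large $n$ there is therefore a set of $\nu$-measure at least $1/4$ on which $E_{\theta+n\omega}$ fills a proportion $1-\eta$ of $(x_n-\rho,x_n+\rho)$.

So for a set of $\theta$ of measure at least $1/4$, the set $E_\theta$ fills a proportion $1-\eta$ of some interval of length $2\rho$. These sets of $\theta$ decrease with $\eta$. Letting $\eta\to0$, we find a set of $\theta$ of positive measure for which $E_\theta$ contains an interval of length $2\rho$, up to a null set.

The unforced map $f$ is finitely renormalizable, and has neither wandering intervals nor non-repelling cycles. Its last renormalization is therefore conjugate on its core to a tent map of slope greater than $\sqrt2$, and is locally eventually onto there (see [MS93]). Consequently there is an interval $J_*$ such that every non-trivial interval in $I$ has an $f$-iterate containing $\overline{J_*}$ in its interior.

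Apply this to $J_*$ itself, and to finitely many intervals such that every interval of length $2\rho$ in $I$ contains one of them. If $\epsilon_0$ is small, the resulting inclusions persist under the forcing. Thus, for all $\theta$:

- every interval of length $2\rho$ in $I$ has an image under some $f_{0,k}$ that contains $J_*$;
- $f_{0,q}(J_*)\supset J_*$, for a fixed $q\ge1$.

Let $\Theta$ be the set of $\theta$ for which $E_\theta$ contains $J_*$ up to a null set. By the first property, $\Theta$ has positive measure. By the second, $\Theta+q\omega\subset\Theta$. Since translation by $q\omega$ is ergodic, $\Theta$ has full measure.

This conclusion cannot hold both for $E$ and for its complement. Hence $\mu$ is ergodic.

5.4. **Conclusion.** The set of generic points of $\mu$ is invariant and has full $\mu$-measure. By (5.5) it has full $\lambda$-measure. It follows that $\mu=\mu_{a,\epsilon}$ is the only acip, which proves (i) of Theorem A. For $\epsilon=0$, uniqueness shows that $\mu_{a_0,0}=\mathrm{Leb}\times\mu_{a_0}$.

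By (5.4), $\log|2ax|$ is $\mu$-integrable. The ergodic theorem and (5.5) then show that the limit in (ii) equals $\chi(a,\epsilon)$ for $\lambda$-almost every point.

Let $(a_j,\epsilon_j)\to(a,\epsilon)$ in $\mathcal W$. The bounds (5.4) are uniform on $\mathcal W$. So the densities of the $\mu_{a_j,\epsilon_j}$ are weakly precompact in $L^1$. Every limit point is the density of an acip of $F_{a,\epsilon}$, hence of $\mu_{a,\epsilon}$. This proves the continuity of $\int u\,d\mu_{a,\epsilon}$ for bounded $u$.

The first bound in (5.4) makes $\log|x|$ uniformly integrable with respect to these measures. So $\chi$ is continuous too, and Theorem B is proved.

Finally, the acip of a quadratic map has a positive exponent [BL91], so $\chi(a_0,0)>0$. By continuity, $\chi>0$ on $\mathcal W$ if $\epsilon_0$ is small. This completes the proof of Theorem A. $\square$

## 6. PROOF OF THE COROLLARIES

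For $a\in\mathcal G$, Corollary 1 follows from Theorems A and B with $a_0=a$. By the theorem quoted in Section 1.1, it remains to consider a map $f_a$ with a hyperbolic periodic attractor. This case is elementary.

For small $\epsilon$, the contraction principle continues the attractor to a cycle of attracting invariant graphs over $\mathbb T$. These carry a unique invariant probability measure, which tends to $\mathrm{Leb}\times\mu_a$ as $\epsilon\to0$. The orbits that avoid a fixed trapping neighborhood are uniformly expanded, with bounded distortion. Every interval of a given length has a definite proportion that enters this neighborhood in bounded time. By the Lebesgue density theorem, the orbits that avoid it form a null set in each fiber. This proves Corollary 1.

For Corollary 2, let $U_\epsilon$ be the union of the intervals $(a_0-\epsilon,a_0+\epsilon)$ over all $a_0\in\mathcal G$ with $\epsilon_0(a_0)\ge\epsilon$. Theorems A and B apply on each of these intervals. Every $a_0\in\mathcal G$ belongs to $U_\epsilon$ for all small $\epsilon$, so $|\mathcal G\setminus U_\epsilon|\to0$ by dominated convergence. $\square$
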